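\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\defect}{def}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\dR}{\mathrm{dR}}

\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Complete subvarieties of Newton strata]{Dimensions of complete
subvarieties of Newton strata in Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
Van der Geer \cite{vdg} showed that a complete subvariety of the moduli
space $\mathcal A_g$ has codimension at least $g$. In characteristic $p$ this
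bound is reached by a closed Newton stratum, the locus of $p$-rank zero
\cite{oort74,koblitz}. We prove here that the same thing happens in every
Shimura variety of abelian type with hyperspecial level at an odd prime, and
even inside each of its closed Newton strata. The largest dimension of a
complete subvariety is always attained by a closed Newton stratum, and it can
be read off from the Dynkin diagram. The proof attaches coweights to a
complete subvariety and bounds them by its generic Newton point. This bound
also helps to explain Kottwitz's observation \cite{kottwitz} that the
codimensions predicted by Chai \cite{chai} for Shimura varieties are those of
the Newton strata in the adjoint quotient.

Several ideas are borrowed. Bounding complete subvarieties by the nilpotence
of the Hodge class is van der Geer's method. The passage from coweights to
Newton points uses the closest point map as presented in \cite{kottwitz}.
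Averaging over Hecke translates, as in section \ref{sec.real}, is a device
familiar from Venkataramana's work \cite{venky}. The $p$-adic part of the
argument rests on the Hodge--Tate period map of Scholze and
Caraiani--Scholze \cite{cs}.

\subsection{The Siegel case}
Let $\xi$ be a symmetric Newton polygon from $(0,0)$ to $(2g,g)$, and let
$W_\xi\subset\mathcal A_g\otimes\bar{\mathbb F}_p$ be the corresponding closed
stratum. By Oort \cite{oort01}, $\dim W_\xi$ is the number of lattice points
$(i,j)$ on or above $\xi$ with $j<i\le g$. Exactly $f$ of these points have
$j=0$, where $f$ is the $p$-rank of $\xi$. Our theorem says that the largest
dimension of a complete subvariety of $W_\xi$ is
\begin{equation}\label{eq.siegel}
\dim W_\xi-f.
\end{equation}
It is attained by the stratum whose polygon is obtained by discarding those
$f$ points. The classical results just recalled are the cases $f=g$ and $f=0$.

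\subsection{Notation for Newton strata}\label{sub.notation}
Let $(G,X)$ be a Shimura datum of abelian type and $p$ an odd prime at which
$G$ is unramified. Let $\Sh$ be the Shimura variety of level $K_pK^p$, with
$K_p$ hyperspecial and $K^p$ sufficiently small, and put $d=\dim\Sh$. Fix an
isomorphism of $\mathbb C$ with $C:=\mathbb C_p$. Put $k=\bar{\mathbb F}_p$
and $\breve{\mathbb Z}_p=W(k)$. We write $\mathcal S$ for Kisin's smooth model
\cite{kisin} over $\breve{\mathbb Z}_p$ and $S$ for its special fiber.

Choose a maximal torus and a Borel subgroup $T\subset B$ of $G$ over
$\mathbb Q_p$. Let $W$ be the absolute Weyl group and $\Delta$ the set of
absolute simple roots, regarded as a Dynkin diagram. The fundamental weights
$\varpi_\alpha$ ($\alpha\in\Delta$) are taken to be trivial on the center. For
$J\subset\Delta$ put $\varpi_J=\sum_{\alpha\in J}\varpi_\alpha$, and put
$\rho=\varpi_\Delta$. On $\mathfrak a=X_*(T)\otimes\mathbb R$ we write
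$x\le y$ if $y-x=\sum c_\alpha\alpha^\vee$ with all $c_\alpha\ge0$; the set of
$\alpha$ with $c_\alpha>0$ is then the \emph{support} of $y-x$. The Frobenius
$\sigma$ acts on $\Delta$ and on $\mathfrak a$. We denote by $\bar x$ the
average of the $\sigma$-orbit of $x\in\mathfrak a$, and the letter $O$ always
stands for a $\sigma$-orbit in $\Delta$.

Let $\mu$ be the dominant Hodge cocharacter, with the sign convention in which
Newton points are $\le\bar\mu$. It is minuscule, and we call
$\alpha\in\Delta$ \emph{special} if $\langle\alpha,\mu\rangle=1$. The Newton
map identifies the Kottwitz set $B(G,\mu)$ with the set $\mathcal N$ of
dominant $\sigma$-invariant $\nu\le\bar\mu$ such that
\[
\langle\varpi_O,\mu-\nu\rangle\in\mathbb Z
\quad\text{whenever $\langle\alpha,\nu\rangle>0$ for $\alpha\in O$}
\]
(see \cite[\S4]{cfs}). For $\nu\in\mathcal N$ let $S_{\le\nu}$ be the closed
subset of points $x\in S$ whose Newton point $\nu_x$ is $\le\nu$. Chai's
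conjecture is now a theorem of Hamacher, Zhang and Shen--Zhang (see
\cite{hamacher19} and \cite[Theorem A]{sz}): $S_{\le\nu}$ is non-empty and
equidimensional, and
\begin{equation}\label{eq.chai}
\codim S_{\le\nu}=\langle\rho,\mu-\nu\rangle+\tfrac12\defect_G(\nu)
=\sum_O m_O(\nu),\qquad
m_O(\nu):=\lceil\langle\varpi_O,\mu-\nu\rangle\rceil.
\end{equation}
The second equality is due to Kottwitz \cite{kottwitz} for split groups and to
Hamacher \cite[\S3]{hamacher15} for unramified ones.

\subsection{Complete subvarieties}
The $\mathbb Q$-structure of $G$ enters through its Tits index. Let $Q$ run
over the maximal proper parabolic $\mathbb Q$-subgroups of $G$, and let
$\Delta_Q\subset\Delta$ be the set of simple roots outside the Levi subgroup
of the standard conjugate of $Q$. Each $\Delta_Q$ is a union of
$\sigma$-orbits. We say that $x\in\mathfrak a$ is \emph{interior} if
\[
\langle\varpi_{\Delta_Q},\mu-x\rangle>0\quad\text{for every $Q$.}
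\]

Call a subset $\Pi\subset\Delta$ a \emph{linking set} if it meets every
$\Delta_Q$ and each of its connected components contains a special root. One
example is the union of all components of $\Delta$ that contain a special
root. For $\nu\in\mathcal N$ define
\begin{equation}\label{eq.c}
c(\nu):=\min_\Pi\,\#\{O:\ O\cap\Pi\ne\emptyset\text{ and }
\langle\varpi_O,\mu-\nu\rangle=0\},
\end{equation}
the minimum being taken over all linking sets. In words, we join the special
roots to the Tits index and count the orbits along the way at which Mazur's
inequality is an equality.

\begin{theorem}\label{thm.main}
Let $\nu\in\mathcal N$.
\begin{enumerate}
\item Every complete subvariety of $S_{\le\nu}$ has dimension at most
\[
\dim S_{\le\nu}-c(\nu).
\]
\item There is an interior $\nu'\le\nu$ in $\mathcal N$ such that
$S_{\le\nu'}$ is complete and has exactly this dimension.
\item If $\nu$ is interior, then $S_{\le\nu}$ is complete. Otherwise none of
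its irreducible components is complete.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor.whole}
Let $c$ be the least cardinality of a linking set. The largest dimension of a
complete subvariety of $S$ is $d-c$. In particular it does not depend on $p$.
Compact subvarieties of $\Sh_{\mathbb C}$ have dimension at most $d-c$.
\end{corollary}

Both statements are proved in section \ref{sec.main}. For $GSp_{2g}$ each
simple root is a set $\Delta_Q$, so that $\Delta$ is the only linking set and
$c(\nu)$ is the $p$-rank. This gives \eqref{eq.siegel}. Here are the values of
$c$ for the main families of isotropic groups over a totally real field, whose
real places are denoted by $\tau$.
\[
\begin{array}{l|c}
\text{group}&c\\ \hline
\text{symplectic, of rank $g$}&g\\
\text{type $C_g$, over a quaternion division algebra}&g-1\\
\text{unitary, of signatures $(r_\tau,s_\tau)$,}&\\
\quad\text{over a division algebra of degree $m\ge1$}
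&\min_\tau\min(r_\tau,s_\tau)-m+1\\
\text{orthogonal, of signature $(2,n)$, $n\ge5$}&2\\
\text{with real factors $SO^*(2n)$, $n\ge5$}&n-2
\end{array}
\]
For instance, take $U(r,s)$ with $1\le r\le s$ over an imaginary quadratic
field. General hyperplane sections of the minimal compactification become
complete subvarieties of $S$ in codimension $(r-1)(s-1)+1$, while Newton
strata do so in codimension $r$.

\subsection{Schubert classes on Newton strata}\label{sub.schubert}
In this subsection $(G,X)$ is of Hodge type. Let $M$ be the centralizer of
$\mu$ in $G_C$, put $P=MB$, and let $\mathcal F=G_C/P$. For
$\lambda=w\mu\in W\mu$ the cell $\mathcal F_\lambda=BwP/P$ has dimension
$\langle\rho,\mu-\lambda\rangle$, and its closure is a union of cells
$\mathcal F_{\lambda'}$ with $\lambda'\ge\lambda$. The classes $s_\lambda$ of
these closures form a basis of $R:=H^*(\mathcal F,\mathbb Q)$, and $s_\lambda$
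has degree $2n$, where
\begin{equation}\label{eq.degree}
d-n=\langle\rho,\mu-\lambda\rangle=\sum_O\langle\varpi_O,\mu-\lambda\rangle.
\end{equation}

A representation of $M$ gives a homogeneous vector bundle on $\mathcal F$ and
an automorphic vector bundle on $\Sh_{\mathbb C}$. The Chern classes of the
former generate $R$, and sending them to the Chern classes of the latter
defines a ring homomorphism
\[
\theta:R\to H^*(\Sh_{\mathbb C},\mathbb Q).
\]
Fix a prime $\ell$ that does not divide the pro-order of $K_p$. As
$\mathcal S$ is smooth, its nearby cycles are constant, and there is a
specialization homomorphism
$H^*(\Sh_C,\mathbb Q_\ell)\to H^*(S,\mathbb Q_\ell)$. Composing $\theta$ with
this map and with restriction, we obtain
\[
\theta_\nu:R\to H^*(S_{\le\nu},\mathbb Q_\ell).
\]

\begin{theorem}\label{thm.vanish}
Let $\lambda\in W\mu$ and $\nu\in\mathcal N$.
\begin{enumerate}
\item If $\theta(s_\lambda)\ne0$, then $\lambda$ is interior.
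\item If $\theta_\nu(s_\lambda)\ne0$, then $\bar\lambda\le\nu$.
\end{enumerate}
\end{theorem}

Part (1) is proved in section \ref{sec.real} and part (2) in
\ref{sub.pfvanish}. Given a complete subvariety $Z$ of $S$, one may think of
the $\lambda$ for which $s_\lambda$ has non-zero degree on $Z$ as the
coweights of $Z$. The theorem says that they are interior, and that their
$\sigma$-averages are bounded by the generic Newton point of $Z$. To produce
complete subvarieties we use the next result, whose proof is in
\ref{sub.pfcomplete}.

\begin{proposition}\label{prop.complete}
If $\nu\in\mathcal N$ is interior, then $S_{\le\nu}$ is complete.
\end{proposition}

\subsection{Comparison with earlier work}
The proofs of Theorem \ref{thm.vanish} and Proposition \ref{prop.complete} do
not use \eqref{eq.chai}. Suppose that $\nu$ is interior, as is automatic when
$\Sh$ is compact, and let $\lambda$ be a coweight of a component $Z$ of
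$S_{\le\nu}$. The summands in \eqref{eq.degree} are integers bounded below by
the numbers $\langle\varpi_O,\mu-\nu\rangle$, so that
$\codim Z\ge\sum_Om_O(\nu)$. Thus one half of Chai's formula follows without
any reference to affine Deligne--Lusztig varieties. The rounding occurs for
the same reason as in \cite{kottwitz}, with the coordinates of $\lambda$ in
place of the valuations of the invariant functions.

The kernel of $\theta$ was determined by Franke \cite{franke} by means of
Eisenstein series, so we claim no novelty for Theorem \ref{thm.vanish}(1); we
give a short direct proof in the form that we need. Tautological rings of
Shimura varieties in characteristic $p$ are studied in \cite{wz}. Proposition
\ref{prop.complete} extends Oort's observation on $p$-rank zero, and is close
to the analysis of Newton strata at the boundary by Lan--Stroh \cite{ls} and
Mao--Wu \cite{mw}. What is added here is Theorem \ref{thm.vanish}(2), together
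with the fact that the resulting upper bound is always attained.

Over $\mathbb C$ the bound of Corollary \ref{cor.whole} need not be attained.
For $\mathcal A_g$ with $g\ge3$ this is a theorem of Keel--Sadun \cite{ks},
and the true maximum was found in \cite{gmst}. We do not classify the
subvarieties that attain our bound in characteristic $p$, nor do we find the
maximum when the generic Newton point is required to equal $\nu$.

\subsection{Passing from Hodge type to abelian type}\label{sub.abelian}
The set $\mathcal N$, its interior elements and the linking sets depend only
on the adjoint datum. By \cite[\S\S1.2, 2.3]{sz} there is a datum
$(G_1,X_1)$ of Hodge type, unramified at $p$ and with the same adjoint datum
as $(G,X)$, having the following property. For suitable levels, each connected
component of $S$ maps finitely onto a component of the special fiber for
$G^{\ad}$, this component is also the image under a finite map of a component
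of the special fiber for $G_1$, and both maps respect Newton points. Finite
surjections preserve and reflect completeness and dimension. Consequently it
is enough to prove the upper bounds in Theorem \ref{thm.main} and Corollary
\ref{cor.whole} for data of Hodge type, and Proposition \ref{prop.complete}
extends to data of abelian type.

\section{Proofs of Theorem \ref{thm.main} and Corollary \ref{cor.whole}}
\label{sec.main}
In this section we assume Theorem \ref{thm.vanish} and Proposition
\ref{prop.complete}. For $\nu\in\mathcal N$ and a linking set $\Pi$ put
\[
m_O(\nu,\Pi):=
\begin{cases}
\max\{m_O(\nu),1\}&\text{if $O\cap\Pi\ne\emptyset$,}\\
m_O(\nu)&\text{otherwise.}
\end{cases}
\]
By \eqref{eq.chai} and \eqref{eq.c}, the minimum over $\Pi$ of
$\sum_Om_O(\nu,\Pi)$ is $\codim S_{\le\nu}+c(\nu)$.

\subsection{The upper bound}\label{sub.upper}
We may suppose that $(G,X)$ is of Hodge type. Let $Z\subset S_{\le\nu}$ be a
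complete subvariety of dimension $n$. The Hodge line bundle $\omega$ is ample
on $\mathcal S$ and automorphic on the generic fiber. Hence $c_1(\omega)^n$ is
non-zero on $S_{\le\nu}$ and lies in the image of $\theta_\nu$. It follows that
$\theta_\nu(s_\lambda)\ne0$ for some $s_\lambda$ of degree $2n$. By Theorem
\ref{thm.vanish}, $\lambda$ is interior and $\bar\lambda\le\nu$.

Let $\Pi$ be the support of $\mu-\lambda$. It meets every $\Delta_Q$, because
$\lambda$ is interior. One passes from $\mu$ to $\lambda$ by a sequence of
simple reflections $\lambda'\mapsto\lambda'-\alpha^\vee$ with
$\langle\alpha,\lambda'\rangle=1$, and the roots used are exactly those in
$\Pi$. When $\alpha$ is used for the first time, the condition
$\langle\alpha,\lambda'\rangle=1$ forces it to be special or adjacent to a
root used earlier. Thus $\Pi$ is a linking set.

The integer $\langle\varpi_O,\mu-\lambda\rangle$ is at least $m_O(\nu)$, since
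$\bar\lambda\le\nu$, and it is positive if $O$ meets $\Pi$. Therefore
\eqref{eq.degree} gives
\begin{equation}\label{eq.upper}
d-n\ge\sum_Om_O(\nu,\Pi)\qquad\text{and}\qquad d-n\ge\#\Pi.
\end{equation}
The first inequality proves part (1) of Theorem \ref{thm.main}.

\subsection{Construction of interior Newton points}
We recall two properties of the closest point map $r$ from $\mathfrak a$ to
the dominant cone \cite[Proposition 1.4.1]{kottwitz}. First, $r(x)$ is the
least dominant element that is $\ge x$; in particular $r$ commutes with
$\sigma$. Second,
\begin{equation}\label{eq.break}
\langle\varpi_\alpha,r(x)\rangle=\langle\varpi_\alpha,x\rangle
\quad\text{whenever $\langle\alpha,r(x)\rangle>0$.}
\end{equation}

\begin{lemma}\label{lem.construct}
For every $\nu\in\mathcal N$ and every linking set $\Pi$ there is an interior
$\nu'\le\nu$ in $\mathcal N$ such that $m_O(\nu')\le m_O(\nu,\Pi)$ for all $O$.
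\end{lemma}
\begin{proof}
Put
\[
x=\bar\mu-\sum_O\frac{m_O(\nu,\Pi)}{\#O}\sum_{\alpha\in O}\alpha^\vee,
\qquad \nu'=r(x).
\]
Then $x$ is $\sigma$-invariant and
$\langle\varpi_O,\mu-x\rangle=m_O(\nu,\Pi)$. In particular $x\le\nu$, whence
$x\le\nu'\le\nu$. The first of these inequalities gives the bound on
$m_O(\nu')$, and \eqref{eq.break} shows that $\nu'\in\mathcal N$.

To see that $\nu'$ is interior it suffices to show that the support $J$ of
$\bar\mu-\nu'=\sum_{\beta\in J}c_\beta\beta^\vee$ contains $\Pi$. Suppose it
does not. Since each component of $\Pi$ contains a special root, there is some
$\alpha\in\Pi\setminus J$ that is special or adjacent to $J$. In either case
\[
\langle\alpha,\nu'\rangle=\langle\alpha,\bar\mu\rangle
-\sum_{\beta\in J}c_\beta\langle\alpha,\beta^\vee\rangle>0.
\]
By \eqref{eq.break} we get
$\langle\varpi_\alpha,\bar\mu-\nu'\rangle
=\langle\varpi_\alpha,\bar\mu-x\rangle>0$, contradicting $\alpha\notin J$.
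\end{proof}

\subsection{End of the proofs}
Apply Lemma \ref{lem.construct} to a linking set that realizes the minimum in
\eqref{eq.c}. Then $S_{\le\nu'}$ is complete by Proposition
\ref{prop.complete}, and by \eqref{eq.chai} its dimension is at least
$\dim S_{\le\nu}-c(\nu)$. Part (1) of the theorem gives equality, so part (2)
holds.

The first assertion of part (3) is Proposition \ref{prop.complete}. If $\nu$
is not interior, there is a $Q$ such that $\langle\varpi_O,\mu-\nu\rangle=0$
for all $O\subset\Delta_Q$. Every linking set meets one of these orbits, so
$c(\nu)\ge1$, and the second assertion follows from part (1).

For the corollary take $\nu=\bar\mu$. Clearly $c(\bar\mu)\le c$, so $S$
contains a complete subvariety of codimension at most $c$. The second
inequality in \eqref{eq.upper} excludes smaller codimension. That inequality
used only part (1) of Theorem \ref{thm.vanish}, so it applies to compact
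subvarieties of $\Sh_{\mathbb C}$ as well.

\section{Proof of the first part of Theorem \ref{thm.vanish}}\label{sec.real}
\subsection{Invariant forms}\label{sub.forms}
Let $H$ be the simply connected cover of $G^{\der}$ and $D$ a connected
component of $X$. Every component of $\Sh(\mathbb C)$ has a finite cover of
the form $\Gamma\backslash D$, with $\Gamma\subset H(\mathbb Q)$ arithmetic
and torsion-free. It is enough to prove the vanishing on such a cover.

The compact dual of $D$ is $\check D=G_{\mathbb C}/P^-$, where $P^-$ is the
parabolic subgroup opposite to $P$. The variety $G_{\mathbb C}/M$ is an affine
space bundle over both $\mathcal F$ and $\check D$, and we use it to identify
$H^*(\check D,\mathbb Q)$ with $R$. Let $x\in D$ have stabilizer $K_x$ in
$H(\mathbb R)$, and let $H_x\supset K_x$ be the corresponding compact form of
$H(\mathbb C)$. The $K_x$-invariants in $\bigwedge T_x^*D\otimes\mathbb C$ can
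be viewed either as the $H(\mathbb R)$-invariant forms on $D$ or as the
$H_x$-invariant forms on $\check D$. All these forms are closed, and the
second algebra is $R\otimes\mathbb C$. By Chern--Weil theory, $\theta$ sends
an element of degree $2n$ to $(-1)^n$ times the class of the corresponding
invariant form on $\Gamma\backslash D$.

\subsection{Averaging over Hecke translates}
Let $\phi$ be a closed form with compact support on $\Gamma\backslash D$.
Regard it as a function on $\Gamma\backslash H(\mathbb R)$ with values in
$\bigwedge T_x^*D\otimes\mathbb C$. Its mean value is $K_x$-invariant, hence
defines an invariant form $\phi^\natural$, and
\begin{equation}\label{eq.mean}
\int_{\Gamma\backslash D}\phi\wedge\zeta
=\int_{\Gamma\backslash D}\phi^\natural\wedge\zeta
\quad\text{for every invariant form $\zeta$.}
\end{equation}

\begin{lemma}\label{lem.average}
The form $\phi^\natural$ is the pointwise limit of a uniformly bounded
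sequence of closed forms with compact support on $\Gamma\backslash D$.
\end{lemma}
\begin{proof}
For $\gamma\in H(\mathbb Q)$ let $T_\gamma$ be the average of the left
translations by the elements of $\Gamma\backslash\Gamma\gamma\Gamma$. It
preserves closedness, compactness of supports and mean values. It does not
increase the $L^2$-norm of a function, nor the sup norms of the function and
of its left-invariant derivatives. A product of two such operators is a convex
combination of others. Hence the closed convex hull of the $T_\gamma\phi$ in
$L^2$ is stable under every $T_\gamma$, and its unique element $f$ of least
norm is fixed by them.

The translates of $f$ that are averaged in $T_\gamma f$ all have the same norm
as $f$, computed with the probability measure on a common finite cover. By
strict convexity they all equal $f$. As $H(\mathbb Q)$ is dense in
$H(\mathbb R)$, the function $f$ is constant, so $f=\phi^\natural$. Thus some
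sequence of convex combinations of the $T_\gamma\phi$ tends to
$\phi^\natural$ in $L^2$. This sequence is uniformly bounded and
equicontinuous, so it converges pointwise.
\end{proof}

\subsection{Restriction to a Levi subgroup}
Fix $Q$, let $L$ be a Levi $\mathbb Q$-subgroup of its preimage in $H$, and
choose $x$ so that the Cartan involution at $x$ preserves $L$. Put
$L_1=L^{\der}(\mathbb R)^\circ$ and $D_L=L_1x$.

\begin{lemma}\label{lem.levi}
For every closed form $\phi$ with compact support on $\Gamma\backslash D$, the
restriction of $\phi^\natural$ to $D_L$ is zero.
\end{lemma}
\begin{proof}
The quotient $Y=(\Gamma\cap L_1)\backslash D_L$ is an orientable manifold of
finite volume. Choose a non-trivial $\mathbb Q$-cocharacter $a$ of the center
of $L$. The map
\[
Y\times\mathbb R_{>0}\to\Gamma\backslash D,\qquad (y,t)\mapsto a(t)y,
\]
is proper. Indeed, $L^{\der}\cdot a(\mathbb G_m)$ is a reductive
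$\mathbb Q$-subgroup of $H$, hence the stabilizer of a rational vector in some
representation, and the $\Gamma$-orbit of that vector is closed and discrete.
So $\phi$ pulls back to a closed form with compact support on
$Y\times\mathbb R_{>0}$.

Let $\eta$ be an $L_1$-invariant form on $D_L$ of degree complementary to that
of $\phi$. It is closed, and Stokes' theorem on $Y\times[1,\infty)$ gives
$\int_Y\phi\wedge\eta=0$. We apply this to each term of the sequence in Lemma
\ref{lem.average}. Dominated convergence yields
$\int_Y\phi^\natural\wedge\eta=0$. Now take for $\eta$ the Hodge star of the
complex conjugate of $\phi^\natural|_{D_L}$.
\end{proof}

\subsection{End of the proof}
Suppose that $\langle\varpi_{\Delta_Q},\mu-\lambda\rangle=0$. We need some
standard facts about boundary components (\cite[\S3]{bb},
\cite[Chapter III]{amrt}). The group $Q$ is the normalizer of a rational
boundary component $F\subset\check D$. A connected normal subgroup $L_h$ of
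$L_1$ acts transitively on $F$. The orbit $D_h=L_hx$ is a Hermitian symmetric
subdomain of $D$, and a partial Cayley transform, which is an element of
$H(\mathbb C)$, carries it onto $F$. That element carries the compact dual
$\check D_h\subset\check D$ onto the Zariski closure $\check F$ of $F$. The
variety $\check F$ is stable and homogeneous under $Q(\mathbb C)$, so it is
the closed orbit of $Q(\mathbb C)$ in $\check D$.

Let $\phi$ be as before and let $z\in R\otimes\mathbb C$ correspond to
$\phi^\natural$. By Lemma \ref{lem.levi} the invariant form on $\check D$ that
represents $z$ vanishes on $T_xD_h$. It therefore vanishes on $\check D_h$,
which is an orbit of a subgroup of $H_x$. So $z$ restricts to zero on
$\check F$.

Let $L_0\supset T$ be the Levi subgroup of $G_{\mathbb C}$ with simple roots
$\Delta\setminus\Delta_Q$. Complex conjugation acts on $\Delta$ by the
opposition involution, because $G^{\ad}_{\mathbb R}$ is an inner form of its
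compact form. Hence $\Delta_Q$ is stable under opposition, and
$Q_{\mathbb C}$ is conjugate to $L_0B^-$, where $B^-$ is opposite to $B$. Thus
$\check F$ is a translate of $L_0P^-/P^-$. Now $L_0/(L_0\cap M)$ is an affine
space bundle over both $L_0P^-/P^-$ and $L_0P/P$, so $z$ restricts to zero on
$L_0P/P\subset\mathcal F$.

The sequence of reflections in \ref{sub.upper} shows that $\lambda$ is
conjugate to $\mu$ under the Weyl group of $L_0$. Hence the closure of
$\mathcal F_\lambda$ lies in $L_0P/P$, and the projection formula gives
$zs_\lambda=0$. By \ref{sub.forms} and \eqref{eq.mean}, $\theta(s_\lambda)$
pairs to zero with every class in $H_c^*(\Gamma\backslash D,\mathbb C)$.
Poincar\'e duality shows that $\theta(s_\lambda)=0$.

\section{Proofs of the second part of Theorem \ref{thm.vanish} and of
Proposition \ref{prop.complete}}
\subsection{The Hodge--Tate period map}\label{sub.ht}
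Fix a Hodge embedding $G\subset GSp(V)$ defining $\mathcal S$, and let $A$ be
the resulting abelian scheme over $\mathcal S$. With our sign convention,
$\mu$ has weights $0$ and $1$ on $V$, and the weights of $\nu_x$ on $V$ are the
slopes of $A_x[p^\infty]$, the slope of $\mu_{p^\infty}$ being $1$. (Some of
the references use the dual convention, which differs from ours by $-w_0$.) We
regard $\Sh_C$ and $\mathcal F$ as adic spaces, and $C'$ denotes a complete
algebraically closed extension of $C$ with a valuation of rank one.

A point $y=gP\in\mathcal F(C')$ determines a $G$-bundle $\mathcal E_y$ on the
Fargues--Fontaine curve of $C'$. Its value on a $\mathbb Q_p$-representation
$V'$ is the modification of $V'\otimes\mathcal O$ given by the lattice
\begin{equation}\label{eq.lattice}
\tilde g\,\mu(\varepsilon)^{-1}(V'\otimes B_{\dR}^+),
\end{equation}
where $\tilde g\in G(B_{\dR}^+)$ lifts $g$ and $\varepsilon$ is a uniformizer
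of $B_{\dR}^+$. Let $\nu_y$ be its dominant slope vector, so that the
Harder--Narasimhan slopes of $\mathcal E_y(V')$ are the weights of $\nu_y$ on
$V'$. We use the following two results.

\begin{enumerate}
\item[(a)] Let $q:\Sh_\infty\to\Sh_C$ be the pro-\'etale $K_p$-torsor of
infinite level at $p$, over which $V_pA$ is identified with
$V\otimes\mathbb Q_p$. There is a morphism
$\pi_{\HT}:\Sh_\infty\to\mathcal F$ that records the Hodge--Tate subspace
$\Lie A(1)\subset V\otimes C'$. For every representation of $M$, the pullback
by $\pi_{\HT}$ of the homogeneous bundle is isomorphic to the pullback by $q$
of the automorphic bundle \cite[Theorem 2.1.3]{cs}.
\item[(b)] Suppose that $\tilde x\in\Sh_\infty(C')$ lies over a point of
$\mathcal S(\mathcal O_{C'})$ with reduction $x$, and put
$y=\pi_{\HT}(\tilde x)$. Then $\nu_y=\nu_x$. This is in \cite[\S4]{cs} for data
of PEL type. For Hodge type it is part of the compatibility between
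$\pi_{\HT}$ and the shtuka on $\mathcal S$; see \cite[\S4]{pr} and
\cite{dhkz}.
\end{enumerate}

\subsection{Slopes on a Schubert variety}
The next lemma is the usual comparison of a Borel reduction with the
Harder--Narasimhan reduction (compare \cite{cfs}). It matters here that $B$ is
defined over $\mathbb Q_p$.

\begin{lemma}\label{lem.slopes}
If $y\in\mathcal F(C')$ lies in the closure of $\mathcal F_\lambda$, then
$\langle\varpi_O,\lambda\rangle\le\langle\varpi_O,\nu_y\rangle$ for all $O$.
\end{lemma}
\begin{proof}
After replacing $\lambda$ by a larger element of $W\mu$, we may assume that
$y=uwP$, with $\lambda=w\mu$ and $u$ in the unipotent radical of $B$. Choose
$N>0$ such that $\chi=N\varpi_O$ is a character of $T$. It is dominant and
$\sigma$-invariant, and $G_{\mathbb Q_p}$ is quasi-split. So the irreducible
representation $V'$ of highest weight $\chi$ and its highest weight line
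$V'_\chi$ are defined over $\mathbb Q_p$.

The lattice \eqref{eq.lattice} equals
$\tilde u\,\lambda(\varepsilon)^{-1}(V'\otimes B_{\dR}^+)$, where the lift
$\tilde u$ may be chosen in the unipotent radical of $B$ and so fixes
$V'_\chi$ pointwise. Its intersection with $V'_\chi\otimes B_{\dR}$ is
therefore $\varepsilon^{-\langle\chi,\lambda\rangle}V'_\chi\otimes B_{\dR}^+$.
Thus $\mathcal E_y(V')$ has a line subbundle of degree
$\langle\chi,\lambda\rangle$. This degree cannot exceed the largest slope,
which is $\langle\chi,\nu_y\rangle$.
\end{proof}

\subsection{Proof of the second part of Theorem \ref{thm.vanish}}
\label{sub.pfvanish}
Let $\mathcal T\subset\Sh_C$ be the tube of $S_{\le\nu}$, that is, the generic
fiber over $C$ of the formal completion of $\mathcal S$ along $S_{\le\nu}$. It
is an open adic subspace. Put $\Lambda=\mathbb Z/\ell^m$. By Berkovich's
theorem \cite[\S3]{berkovich}, the cohomology of a subscheme of the special
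fiber with coefficients in the nearby cycles is the cohomology of its tube.
Since $\mathcal S$ is smooth, this gives
\begin{equation}\label{eq.tube}
H^*(S_{\le\nu},\Lambda)\simeq H^*(\mathcal T,\Lambda),
\end{equation}
and under this isomorphism specialization from $\Sh_C$ becomes restriction to
$\mathcal T$.

Put $\mathcal T_\infty=q^{-1}(\mathcal T)$. The map $q$ is a limit of finite
\'etale Galois covers of degree prime to $\ell$. The normalized traces split
the map $\Lambda\to Rq_*\Lambda$, and so
$H^*(\mathcal T,\Lambda)\to H^*(\mathcal T_\infty,\Lambda)$ is injective.

Now suppose that $\bar\lambda\not\le\nu$, so that
$\langle\varpi_O,\lambda\rangle>\langle\varpi_O,\nu\rangle$ for some $O$. By
\ref{sub.ht}(b) and Lemma \ref{lem.slopes}, no rank one point of
$\mathcal T_\infty$ maps to the Schubert variety
$\overline{\mathcal F}_\lambda$. Every point of $\mathcal T_\infty$ has a rank
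one generalization with the same support, and hence $\pi_{\HT}$ maps all of
$\mathcal T_\infty$ to the complement of $\overline{\mathcal F}_\lambda$. The
cycle class of $\overline{\mathcal F}_\lambda$ vanishes on that complement.

Choose $N>0$ such that $Ns_\lambda$ is, in the torsion-free ring
$H^*(\mathcal F,\mathbb Z)$, an integral polynomial in Chern classes of bundles
coming from representations of $M$. By \ref{sub.ht}(a) the same polynomial in
the Chern classes of the automorphic bundles vanishes in
$H^*(\mathcal T_\infty,\Lambda)$. It then vanishes in
$H^*(\mathcal T,\Lambda)$, and by \eqref{eq.tube} in
$H^*(S_{\le\nu},\Lambda)$. Letting $m$ tend to infinity, we find that
$N\theta_\nu(s_\lambda)=0$.

\subsection{Proof of Proposition \ref{prop.complete}}\label{sub.pfcomplete}
Madapusi Pera \cite[Theorems 1 and 2]{mp} constructs a smooth projective
toroidal compactification $\bar{\mathcal S}$ of $\mathcal S$ whose boundary is
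a relative normal crossings divisor. It maps to a Faltings--Chai
compactification of the Siegel variety, taking strata to strata. Consequently
$A$ extends to a semi-abelian scheme over $\bar{\mathcal S}$ whose toric rank
is constant along each stratum.

Assume that $S_{\le\nu}$ is not complete. We must show that $\nu$ is not
interior. There is a morphism $\Spec k[[t]]\to\bar{\mathcal S}$ taking the
generic point to a point $x$ of $S_{\le\nu}$ and the closed point to the
boundary. Write the complete local ring at that boundary point as
$\breve{\mathbb Z}_p[[z_1,\dots,z_d]]$, the boundary being $z_1\cdots z_e=0$.
For $i\le e$ the image of $z_i$ in $k[[t]]$ is a unit times a positive power
of $t$. Lifting these units and the images of the other coordinates, we obtain
a morphism
\[
\Spec\mathfrak R\to\bar{\mathcal S},\qquad
\mathfrak R:=\breve{\mathbb Z}_p[[t]],
\]
which takes $\Spec\mathfrak R[1/t]$ into $\mathcal S$ and the locus $t=0$ into
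a single boundary stratum. Over $t=0$ the group $A$ is an extension of an
abelian scheme by a split torus of some rank $h>0$. By the rigidity of tori
\cite[Chapter II, \S1]{fc}, the $p$-divisible group of this torus lifts to a
closed subgroup $\mathcal H\simeq\mu_{p^\infty}^h$ of $A[p^\infty]$ over
$\mathfrak R$.

The scheme $U=\Spec\mathfrak R[1/pt]$ is connected. Pull back to it the tower
of infinite level at $p$, and choose a connected component $\tilde U$. Over
$\tilde U$ the Tate module $V_p\mathcal H$ is a constant subspace $E'$ of
$V\otimes\mathbb Q_p$. We examine $E'$ at two geometric points of $U$.

First use the map $\mathfrak R\to C[[t]]=\mathbb C[[t]]$, which is an arc in
the complex toroidal compactification. There the Tate module of the toric part
is given by the lowest step of the weight filtration attached to a rational
boundary component, and this filtration is split by a $\mathbb Q$-cocharacter
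of $G$ (see \cite[\S2]{mp}). Hence $E'$ is a $G(\mathbb Q_p)$-translate of
$E\otimes\mathbb Q_p$, where $E\subset V$ is an isotropic $\mathbb Q$-subspace
of dimension $h$ whose stabilizer $Q'$ is a parabolic subgroup of $G$. This
subgroup is proper, since a non-zero sub-Hodge structure of $V$ cannot be
isotropic.

The line $\det E\subset\bigwedge^hV$ has stabilizer $Q'$. It therefore
generates an absolutely irreducible summand $V'$ of $\bigwedge^hV$, with
highest weight $\chi$, say. If $Q$ is a maximal proper parabolic
$\mathbb Q$-subgroup containing $Q'$, then
\begin{equation}\label{eq.chi}
\langle\chi,\alpha^\vee\rangle>0\quad\text{for all $\alpha\in\Delta_Q$.}
\end{equation}

Second, the $p$-adic completion of $\mathfrak R[1/t]$ is a discrete valuation
ring with residue field $k((t))$. Let $C'$ be a completed algebraic closure of
its fraction field. We get a point of $\mathcal S(\mathcal O_{C'})$ reducing to
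$x$, and we lift its generic point to $\tilde U$. Let $y$ be the image of the
lift under $\pi_{\HT}$. As $\mathcal H$ is multiplicative, the Hodge--Tate
subspace contains $E'\otimes C'$. This means that the lattice
\eqref{eq.lattice} for $V$ contains $\varepsilon^{-1}E'\otimes B_{\dR}^+$. The
line $\det E'\subset V'\otimes\mathbb Q_p$ thus defines a line subbundle of
$\mathcal E_y(V')$ of degree at least $h$.

By \ref{sub.ht}(b), and because the weights of $\bar\mu$ on $V$ lie in
$[0,1]$, we conclude that
\[
h\le\langle\chi,\nu_x\rangle\le\langle\chi,\nu\rangle
\le\langle\chi,\bar\mu\rangle\le h.
\]
So $\langle\chi,\bar\mu-\nu\rangle=0$. By \eqref{eq.chi} the support of
$\bar\mu-\nu$ is disjoint from $\Delta_Q$, and $\nu$ is not interior.

\end{document}
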